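\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ss}{\mathcal S}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Tilings of the plane and dense phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From a set of Wang tiles we build a nearest-neighbour interaction on $\ZZ^2$, with finitely many spin values and finite energies, which has a first-order phase transition at a dense set of temperatures in $(0,1]$. On every compact range of these temperatures the phenomenon survives all small perturbations of the interaction. Hence some open set of interactions contains no open single-phase region, and the pressure is nowhere analytic on it: the strong form of the Gibbs phase rule is false for finite-range interactions.
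\end{abstract}

\keywords{Wang tilings, pressure, Gibbs phase rule, renormalization.}
\maketitle

\section{Introduction}

Let $\Aa$ be a finite set of spin values. An \emph{interaction} on $\Aa^{\ZZ^2}$ is a translation-invariant family $\Phi=(\Phi_Y)$ of real functions, indexed by the finite non-empty sets $Y\subset\ZZ^2$, where $\Phi_Y$ depends only on the spins in $Y$. All energies are finite, so no configuration is forbidden. The interaction is \emph{nearest-neighbour} if $\Phi_Y=0$ unless $Y$ is a site or a pair of adjacent sites. Write $t(Y)$ for the least cardinality of a connected set containing $Y$. For $\lambda>0$, the norm
\[
\|\Phi\|_\lambda=\sum_{Y\ni0}e^{\lambda t(Y)}\sup|\Phi_Y|
\]
defines a Banach space $\mathcal B_\lambda$ of exponentially decaying interactions, which contains all those of finite range. The \emph{pressure} is
\[
P(\Phi)=\lim_{L\to\infty}\frac1{L^2}\log\sum_{\sigma}\exp\Big(-\sum_Y\Phi_Y(\sigma)\Big),
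\]
where $\sigma$ runs over the configurations on the torus $(\ZZ/L\ZZ)^2$ and $Y$ over its subsets of diameter less than $L/10$.

The pressure is convex, and its tangent functionals at $\Phi$ correspond to the translation-invariant Gibbs measures of $\Phi$ \cite{Is,Ru2}. We call the ergodic ones \emph{phases}. If $\beta\mapsto P(\beta\Phi)$ is not differentiable at $\beta$, then two phases with different mean energies coexist at temperature $1/\beta$. This is a \emph{first-order transition}.

A set of Wang tiles gives a nearest-neighbour interaction, which counts the edges where colors disagree. If tilings exist, its ground states are the invariant measures on the space of tilings. Their tile frequencies form a convex set. Chazottes, Gambaudo and Gautero \cite{CGG} identify this set with the zero set of an asymptotic Thurston semi-norm, and conclude with questions about its shape. The shape matters because it is a phase diagram: if the tiles receive chemical potentials, each flat piece of the boundary is a coexistence of ground states. This point of view comes from \cite{CGU}, where stability under perturbation is left open. We show that a wild shape of this set can persist when mismatches are allowed, the temperature is positive, and the interaction is perturbed in any direction.

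\begin{theo}\label{main}
There exist a finite set $\Aa$, a nearest-neighbour interaction $H$ on $\Aa^{\ZZ^2}$ and $\lambda>0$ with the following property. If $B>1$ and $\|\Phi\|_\lambda\le10^{-6}B^{-3}$, then the function
\[
\beta\longmapsto P\big(\beta(H+\Phi)\big)
\]
fails to be differentiable on a dense subset of $[1,B]$. In particular, $H$ has a first-order transition at a dense set of temperatures in $(0,1]$.
\end{theo}

Apply the theorem along the rays that meet the open set
\[
\mathcal U=\{\beta(H+\Phi):\ 1<\beta<2,\ \|\Phi\|_\lambda<10^{-7}\}.
\]

\begin{cor}\label{cor}
Let $V$ be a linear subspace of $\mathcal B_\lambda$ containing $H$, for instance the nearest-neighbour interactions, those of a given range, or $\mathcal B_\lambda$ itself. Interactions with several phases are dense in the non-empty open subset $\mathcal U\cap V$ of $V$. The pressure is not of class $C^1$ on any non-empty open subset of $\mathcal U\cap V$.
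\end{cor}

\section{The phase rule and signed binary expansions}\label{digits}

\noindent$\bullet$ {\bf The Gibbs phase rule:} We first recall the background. By convexity, the interactions with a single phase form a dense $G_\delta$ set. This is the weak form of the phase rule. The strong form is the familiar picture of open single-phase regions, with analytic pressure, separated by manifolds of coexistence. See Ruelle \cite{Ru} and Wightman's introduction to \cite{Is}. For finite-range interactions the picture is correct in dimension one, at high temperature, and in the setting of Pirogov--Sinai theory \cite{PS,Za}.

It is known to fail in spaces of slowly decaying interactions \cite{Is,DvE,Is2}; see the survey in \cite[\S2.6]{EFS}. For potentials that are merely continuous, Kucherenko and Quas \cite{KQ} prescribe the pressure almost at will on a half-line of inverse temperatures. These results depend on the long range of the interaction.

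For finite range, tilings produce pathologies under hard constraints or as the temperature tends to zero. Sets of frequencies can be very general convex sets \cite{CGHU}, and Gibbs measures need not converge upon cooling \cite{CH,CS,GST}. Gayral and Sablik \cite{GS} show that such limiting behaviour can be destroyed by perturbations. At positive temperature, Mi\c ekisz and Taati \cite{MT} obtain non-periodic Gibbs measures in dimension four. We know of no published finite-range interaction with finite energies whose transitions are dense in an interval of temperatures.

Our tile set rests on the fixed-point method of Durand, Romashchenko and Shen \cite{DRS}. We also borrow their way of filling holes, and their classification of errors into islands, which goes back to G\'acs \cite{Ga}. The renormalization is in the spirit of \cite{GKK}, and the treatment of unstable phases in that of \cite{Za}. Persistence comes from overlapping expanding maps, as for the blenders of Bonatti and D\'\i az \cite{BD}. Corollary \ref{cor} may be compared with Newhouse's open sets in which homoclinic tangencies are dense \cite{Ne}.

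\medskip
\noindent$\bullet$ {\bf Signed binary expansions:} Our model will choose one digit in $\{-1,0,1\}$ at each scale. It gains most by spelling a binary expansion of a number that varies with the temperature. We study here the recursion that governs this choice.

Fix an integer $N\ge1000$ and a real number $b\ge1$, and set
\[
\ell_k=N^k,\qquad r_k=\ell_{k+1}^{-2},\qquad\delta=10^{-4}b^{-2},\qquad\eta_k=\delta e^{-2^k}.
\]
Note that $\sum\eta_k\le\delta$. The letter $C$ denotes constants depending only on $N$ and, later, on the tile set. \emph{Words} are written in the digits $-1,0,1$, and $w|j$ is the prefix of $w$ of length $j$.

A \emph{sequence of centres} is a real sequence with $\beta_0=b$ and $|\beta_{k+1}-\beta_k|\le r_k/4$. Let $O_k$ and $O'_k$ be the open complex discs with centre $\beta_k$ and radii $r_k$ and $r_k/2$. Then $O_{k+1}\subset O'_k$, and $\beta_\infty=\lim\beta_k$ belongs to all the discs. A \emph{system of corrections} gives, for each word $w$ of length $k+1$, three functions $e^0_w,e^1_w,e^2_w$. They are holomorphic on $O_k$ and real on the real axis. On $O'_k$ they are bounded by $\eta_k$, and so are their first two derivatives.

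Put
\[
x(\beta)=\log\frac{(3/2)^\beta+(1/2)^\beta}{2}.
\]
Starting from $x_\emptyset=x(\beta)$, $y_\emptyset=\beta$ and $F_\emptyset=0$, define, for a word $w$ of length $k$ and a digit $d$,
\begin{equation}\label{rec}
\begin{gathered}
x_{wd}=2x_w-dy_w+e^1_{wd},\qquad y_{wd}=y_w+e^2_{wd},\\
F_{wd}=F_w+\ell_{k+1}^{-2}\big((4d+4)x_w+(2-d^2)y_w+e^0_{wd}\big).
\end{gathered}
\end{equation}
Wherever the corrections involved obey their bounds, and in particular on $O_k$,
\begin{equation}\label{der}
|y_w-\beta|,\ |y'_w-1|\le\delta,\qquad|x'_w|,\ |x''_w|\le C2^k,\qquad|F'_w|,\ |F''_w|\le C .
\end{equation}
Thus $\ell_k^2F_w$, $x_w$ and $y_w$ vary by at most $C$ on $O_k$. For an infinite word $\bw$ let $F_\bw=\lim F_{\bw|k}$. Wherever all corrections obey their bounds, the convergence is uniform in $\bw$, and so is that of the first two derivatives.

For real $\beta$ and $|w|=k$ we write
\[
p_k=\max_{|u|=k}F_u,\qquad\Delta_w=\ell_k^2\,(p_k-F_w).
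\]
A word is \emph{tame} at $\beta$ if $|x_u|\le0.6\beta$ for each of its finite prefixes $u$, itself included. The empty word is tame, since $|x(\beta)|\le\beta\log(3/2)$ on $O_0\cap\mathbb R$.

\begin{lemma}\label{tame}
Let $\beta$ be a real point at which the corrections involved obey their bounds. A finite or infinite word which maximizes $F$ among words of its length is tame. Moreover, for $|w|=k\ge j$,
\begin{gather*}
|F_w-F_{w|j}|\le C(b+|x_{w|j}|)\,\ell_j^{-2},\qquad|p_k-p_j|\le Cb\,\ell_j^{-2},\\
|x_w|+|y_w|\le C\big(b+\sqrt{b\Delta_w}\big).
\end{gather*}
\end{lemma}

\begin{proof}
The quantity $|x_w|+\beta+2\delta$ at most doubles when a digit is appended. This gives the first inequality.

Let $u$ be tame of length $j$, and let $z=2x_u/\beta\in[-1.2,1.2]$. Then $x_{ud}$ is within $2\delta$ of $\beta(z-d)$. Also $\ell_{j+1}^2F_{ud}$ is within $3\delta$ of $-\beta(z-d)^2$ plus a term independent of $d$. Some digit satisfies $|z-d|\le1/2$. By choosing such digits repeatedly we obtain tame extensions of $u$ of every length.

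Suppose that $w$ begins with $ud$ and that $ud$ is not tame. Then $|z-d|\ge0.59$. Compared with the extension just described, $w$ loses at least $0.09\beta\ell_{j+1}^{-2}$ at this digit. Prefixes of length $j+n$ of either word satisfy $|x|\le2^{n+1}\beta$. So for either word the later digits contribute at most
\[
\beta\ell_{j+1}^{-2}\sum_{n\ge1}20\cdot2^nN^{-2n}\le10^{-4}\beta\ell_{j+1}^{-2}.
\]
Hence $w$ is not a maximizer. If $|w|=k$, we also obtain $\Delta_w\ge\beta N^{2(k-j-1)}/20$, while $|x_w|\le2^{k-j+1}\beta$. This proves the third inequality, which is obvious for tame words. The second follows from the first, because maximizers are tame and have tame extensions.
\end{proof}

Let $n_i$ be the least integer with $2^{n_i}>48b^2/r_i$, and let $\gamma_i=1/(4b\,\ell_{n_i}^2)$. For fixed $b$, the sequence $\gamma_i$ decays only exponentially.

\begin{lemma}\label{cross}
Suppose that $\beta_0=\dots=\beta_i=b$ and that the corrections vanish for words longer than $i+1$. Then there are a real $\beta^*$ with $|\beta^*-b|\le r_i/8$ and two infinite words $\bw,\bw'$, both maximizing $F$ at $\beta^*$, such that $|F'_\bw(\beta^*)-F'_{\bw'}(\beta^*)|\ge\gamma_i$.
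\end{lemma}

\begin{proof}
Work on $I=[b-r_i/8,b+r_i/8]$ and put $\xi_w=x_w/\beta$. The number $\beta^2\xi'_\emptyset$ equals $\log2$ minus the entropy of the probability vector proportional to $(3^\beta,1)$. So it lies in $[0.13,0.7]$. By \eqref{rec} and \eqref{der} we have $|\xi'_{wd}-2\xi'_w|\le5\delta$, and therefore
\begin{equation}\label{expand}
2^{|w|}/10\le b^2\xi'_w\le2^{|w|}.
\end{equation}
Consequently no word of length $n_i$ is tame at both ends of $I$.

For each word of length $n_i$, consider the closed set of points of $I$ at which it begins some maximizing infinite word. These finitely many sets cover $I$, and none contains both ends, by Lemma \ref{tame}. So two of them meet, at a point $\beta^*$. We get maximizers $\bw,\bw'$ at $\beta^*$ whose longest common prefix has length $j<n_i$.

The derivative of $F_\bw/\beta$ is a sum of terms $\ell_{n+1}^{-2}\big((4d+4)\xi'_{\bw|n}+\theta\big)$, where $d$ is the digit following $\bw|n$ and $|\theta|\le7\delta$. The terms with $n<j$ are the same for $\bw$ and $\bw'$. Use $2^jb^{-2}\ell_{j+1}^{-2}$ as a unit. By \eqref{expand}, the terms with $n=j$ differ by at least $0.39$, and the later ones by at most $10^{-4}$ in total. Since $F_\bw-F_{\bw'}$ vanishes at $\beta^*$, its derivative there is $\beta^*$ times that of $(F_\bw-F_{\bw'})/\beta$. The lemma follows.
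\end{proof}

\section{Wang tilings}\label{wang}

A set of Wang tiles is a subset $\tau\subset\Cc^4$, where $\Cc$ is a finite set of colors and the four entries are the colors of the sides $W,E,S,N$. A \emph{pattern} assigns tiles to a set of sites. It is \emph{valid} if adjacent tiles have the same color on their common side. Distances are taken in the sup norm, and $B(v,r)$ is the closed ball.

\begin{prop}\label{tiles}
There exist $N\ge1000$ and a non-empty set of Wang tiles $\tau=\tau_{-1}\sqcup\tau_0\sqcup\tau_1$, in which tiles of different classes never match, together with
\begin{itemize}
\item a \emph{charge} $q=(q_1,q_2):\tau\to\{(0,0),(1,0),(0,1)\}$;
\item for each digit $d$, an injective map $S_d$ from $\tau$ to valid $N\times N$ patterns over $\tau_d$, whose values are called \emph{macro-tiles},
\end{itemize}
such that the following properties hold.
\begin{enumerate}
\item[(T1)] $S_d(t)$ and $S_d(t')$ match along a side if and only if $t$ and $t'$ do. In a valid pattern on $B(v,3N)$, the site $v$ lies in exactly one macro-tile, and the four adjacent $N\times N$ squares are macro-tiles too.
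\item[(T2)] A valid pattern on the ring $\{u:|u-v|=6\}$ has a unique valid extension to $B(v,6)$.
\item[(T3)] Let a pattern be valid within distance $6$ of a macro-tile $S_d(t)$. The patterns on the balls $B(v,6)$, for $v$ in the macro-tile, counted up to translation and with multiplicity, depend only on $d$ and $q(t)$.
\item[(T4)] The total charge of $S_d(t)$ is $\big(4d+4+2q_1(t),\ 2-d^2-dq_1(t)+q_2(t)\big)$.
\end{enumerate}
\end{prop}

Property (T3) says that a short-range energy sees nothing of a macro-tile except its digit and its charge. It is related to exact regularity in tiling cohomology \cite{Sa} and to Mi\c ekisz's strict boundary condition \cite{Mi}. The proof of the proposition takes three constructions. The first two apply to any set $\tau\subset\Cc^4$ equipped with a charge.

\medskip
\noindent{\bf Balancing a circuit:}

\noindent A \emph{gate} is a subset of $\{0,1\}^4$, possibly with a name taken among the three charges. A \emph{circuit} is an $a\times a$ array of vertices with a gate at each of them. Every vertex has four edges, so some edges dangle at the border. A \emph{solution} puts a bit on each edge so that the four bits at each vertex, read in the order $W,E,S,N$, belong to its gate. Its \emph{census} is the multiset of pairs (gate, four bits) over all vertices.

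Take three bundles of consecutive columns $X_W,Y,X_E$, from left to right, and three bundles of consecutive rows $X_S,Y',X_N$, from bottom to top. The lines of each $X$-bundle are indexed by $\Cc^4$, and those of $Y$ and $Y'$ by $\Cc$. Leave four empty lines between bundles and along the border. We draw the following straight wires.
\begin{itemize}
\item Each line of an $X$-bundle carries a wire from its first to its last vertex.
\item Each row of $Y'$ carries two \emph{side wires}. One comes in by the west dangling edge and stops just after crossing $X_W$. The other comes in from the east and stops just after crossing $X_E$. The columns of $Y$ are treated likewise. So the wires of side $s$ cross $X_s$ and nothing else.
\item Two \emph{parity wires} lie in empty rows between $X_S$ and $Y'$. They start just left of $X_W$ and stop just right of it.
\end{itemize}
Edges outside the wires carry $0$. The bit is constant along each wire, and crossing wires ignore each other, with three exceptions.
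\begin{enumerate}
\item Two crossing $X$-wires with the same index carry the same bit.
\item Suppose that the wire $t$ of $X_s$ carries $1$. Then the side wire $c$ crossing it carries $1$ if $t_s=c$, and $0$ otherwise.
\item On crossing the wire $t$ of $X_W$, a parity wire adds the bit of that wire modulo $2$. If $t\notin\tau$ the gate also forces that bit to be $0$. If $t\in\tau$ the gate is named $q(t)$. One parity wire starts with $0$ and ends with $1$, and the other starts with $1$ and ends with $0$.
\end{enumerate}
These rules specify the gates. In a solution, (1) attaches one bit to each index $t\in\Cc^4$. At most one of these bits is $1$, by (2). By (3) exactly one is, and its index belongs to $\tau$. It determines all other bits, and conversely every $t\in\tau$ gives a solution. Two solutions placed side by side agree on their common dangling edges exactly when the two tiles match.

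\emph{The census of the solution $t$ depends only on $q(t)$.} Indeed, exactly one wire carries $1$ in each $X$-bundle and on each side. This settles the vertices where no wires cross, since parallel wires of one bundle have the same gates there, and the ends of the parity wires have fixed bits. Where two bundles cross we see a rectangle with two kinds of gates. Call special the gates of rule (1), and the gates of rule (2) with $t_s=c$. In such a rectangle every $X$-wire meets one special gate, every side wire meets $|\Cc|^3$ of them, and the two wires carrying $1$ cross at a special gate. So the census of the rectangle does not depend on $t$. Finally, the parity wires carry opposite bits throughout. Their two gates on the column $t$ therefore show $(0,1,1,1)$ and $(1,0,1,1)$, and their two gates on any other column show $(0,0,0,0)$ and $(1,1,0,0)$. This part of the census depends only on the name $q(t)$.

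Note that exactly one named gate shows $(0,1,1,1)$, and that its name is $q(t)$.

\medskip
\noindent{\bf Hiding the addresses:}

\noindent We now draw the circuit with Wang tiles, in such a way that no tile knows both a bit and its own position. Let $M=a^2+2$, and let $\iota:(\ZZ/a\ZZ)^2\to\{2,\dots,M-1\}$ be the lexicographic enumeration. Write $g_\alpha$ for the gate with address $\alpha$. Divide the sites of $(\ZZ/aM\ZZ)^2$ into \emph{nodes} $M\alpha$, \emph{tracks} $\{M\alpha+(i,0)\}$ and $\{M\alpha+(0,i)\}$, and \emph{rooms} $\{M\alpha+(i,j)\}$, where $0<i,j<M$. On both tracks of $\alpha$ the site $i=\iota(\alpha)$ is marked \emph{tick}. On the horizontal track the site $i=1$ is marked \emph{plug}. Other track sites are marked \emph{plain}. The tile set $\mathsf B(\tau,q)$ consists of the following tiles.
\begin{itemize}
\item One tile for each site of a room. An edge inside a room is colored by its position. An edge between a room and a track is colored by the side of the room (top, bottom, left or right) and the mark of the track site. The edge just above the plug of $\alpha$ also records $g_\alpha$.
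\item For each bit $c$ and each mark $\mu\in\{\text{plain},\text{tick}\}$, two track tiles, with colors
\[
\big((\mathsf h,c),(\mathsf h,c),(\text{top},\mu),(\text{bottom},\mu)\big),\quad
\big((\text{right},\mu),(\text{left},\mu),(\mathsf v,c),(\mathsf v,c)\big).
\]
\item For each gate $g$ and each $\mathbf c=(c_W,c_E,c_S,c_N)\in g$, a node tile and a plug tile, with respective colors
\begin{gather*}
\big((\mathsf h,c_W),(g,\mathbf c),(\mathsf v,c_S),(\mathsf v,c_N)\big),\\
\big((g,\mathbf c),(\mathsf h,c_E),(\text{top},\text{plug}),(\text{bottom},\text{plug},g)\big).
\end{gather*}
\end{itemize}

Consider a valid pattern on a square, at distance more than $3M$ from its border. Every site is within distance $1$ of a room tile. A room tile forces its whole room, and four rows of correctly marked track or plug tiles around it. The four corner sites can only hold node tiles. Across each track lies another room, also flanked by nodes, and hence aligned with the first. The position of the tick forces it to have the correct address. The plugs force the correct gates, and bits are constant along tracks. So the pattern is cut, in a unique way, into blocks of side $aM$, each displaying the solution of some $t\in\tau$.

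Two such blocks match exactly when the corresponding tiles do. A block contains each room tile once, and its other tiles can be counted from the census. So \emph{the multiset of tiles in the block of $t$ depends only on $q(t)$.}

Call a color $(g,(0,1,1,1))$ a \emph{flag} if $g$ has a name. The block of $t$ contains exactly one tile whose west color is a flag, and the name in this flag is $q(t)$.

\medskip
\noindent{\bf Closing the loop:}

\noindent We recall the construction of \cite[\S2.2]{DRS}. To a program $\pi$ for a fixed deterministic universal machine, and a large integer $m$, it associates a tile set $\mathsf U$. The tiles carry coordinates modulo $2^m$, which cut a valid pattern on a square into blocks of side $2^m$. The middle of each side of a block displays a string of bits, which we take of length $m^2$. Wires bring the four strings to a central zone, which holds the space-time diagram of an accepting run of $\pi$ on $m$ and these strings. Other sites are blank. A block is thus determined by its four strings, and it exists exactly when $\pi$ accepts them in the available time, which is of order $2^m$. The tiles are coded by $O(m)$ bits. Membership in $\mathsf U$ can be tested in time polynomial in $m$ and the length of $\pi$.

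We arrange that, within distance $12$ of the sides of a block, there are only blank sites and straight wires perpendicular to the sides. A block then determines any valid pattern on its $12$-neighbourhood. We also add to each tile a digit $d$, which must agree between neighbours.

Associate the first three wires of the west side with the three charges. For a digit $d$ and a charge $q$, let $(\nu_1,\nu_2)$ be the vector written in (T4). Its entries are non-negative and $\nu_1+\nu_2\le12$. When the digit is $d$ and the wire associated with $q$ carries $1$, we give charge $(1,0)$ to its first $\nu_1$ tiles and charge $(0,1)$ to the next $\nu_2$. All other tiles of $\mathsf U$ have charge $(0,0)$.

Let $\tau$ be the set of valid $13\times13$ patterns over $\mathsf U$. The color of a side is the pattern formed by the $12$ rows or columns nearest to it. The class and the charge $q$ are those of the central tile. Code these colors by strings of a common length $O(m)$, and let $\Cc$ be the set of all strings of that length.

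The colors of $\mathsf B(\tau,q)$ are then described by $O(m)$ bits. We code them by strings of length $m^2$, whose first three bits indicate whether the color is a flag with the first, second or third name. The gate at a given address is found by arithmetic on $O(m)$ bits, one test of membership in $\tau$, and one evaluation of $q$. So membership in $\mathsf B(\tau,q)$ can be tested in time polynomial in $m$ and the length of $\pi$. This test reads $\pi$ but does not run it. As in \cite[\S2.3]{DRS}, take for $\pi$ the program which reads its own text and performs the test. Then take $m$ so large that all its runs fit in the central zone. The blocks of $\mathsf U$ now correspond exactly to the tiles of $\mathsf B(\tau,q)$.

\begin{proof}[Proof of Proposition \ref{tiles}]
Let $N=2^maM$. To form $S_d(t)$, take the $\mathsf B(\tau,q)$-block of $t$ and replace each tile by its $\mathsf U$-block with digit $d$. Then replace each site by the $13\times13$ window around it. This makes sense because $\mathsf U$-blocks determine their neighbourhoods.

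A valid $\tau$-pattern on a square is the family of windows of a valid $\mathsf U$-pattern. So (T1) follows from the two decompositions into blocks. The $\tau$-patterns of radius $6$ centred in a $\mathsf U$-block are determined by that block. Hence (T3) follows from our count of the tiles in the block of $t$. Property (T4) holds because this block has a single flag on a west side.

For (T2), consider the windows given on the ring. Those containing a given site of $B(v,12)$ have centres forming a non-empty connected part of the ring, so they agree at that site. They therefore define a $\mathsf U$-pattern on $B(v,12)$. It is valid, since any two adjacent sites lie in one of the four corner windows. Its windows give a valid extension, and the only possible one.
\end{proof}

For a word $w=d_0\cdots d_{k-1}$ and $t\in\tau$, the pattern $S_w(t)=S_{d_0}\circ\dots\circ S_{d_{k-1}}(t)$ has side $\ell_k$. We call it the \emph{macro-tile of level $k$} with word $w$ and type $t$. The word and the type can be read from the pattern. Macro-tiles of level $0$ are single tiles.

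\begin{lemma}\label{recog}
In a valid pattern on $B(v,4\ell_k)$, the site $v$ lies in exactly one macro-tile of level $k$. The four adjacent squares of side $\ell_k$ are macro-tiles with the same word and with matching types.
\end{lemma}

\begin{proof}
This is clear for $k=0$. Assume it for $k$, and let the pattern be valid on $B(v,4\ell_{k+1})$. The macro-tiles of level $k$ meeting $B(v,4\ell_{k+1}-4\ell_k)$ lie on one grid and have the same word. Their types form a valid pattern on a ball of radius at least $3N$. Apply (T1) to this pattern. Uniqueness holds because any macro-tile of level $k+1$ containing $v$ is made of macro-tiles of this grid.
\end{proof}

\section{Reduction to signed binary expansions}

We can now define the model. Let $\Aa=\tau\times\{0,1\}$. The interaction $H$ gives energy $J$ to each pair of adjacent tiles whose colors disagree. It gives to a single spin $(t,s)$ the energy
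\[
0\ \text{ if }q(t)=(0,0),\qquad-1\ \text{ if }q(t)=(0,1),\qquad-\log(\tfrac12+s)\ \text{ if }q(t)=(1,0).
\]
The constant $J$ is large and depends only on $\tau$; the constants $C$ do not depend on it. Put $\kappa=20\log N$ and $\lambda=\kappa+3$. From now on we fix $b\ge1$ and $\Phi$ with $\|\Phi\|_\lambda\le10^{-6}b^{-3}$, and we write
\[
p(\beta)=P\big(\beta(H+\Phi)\big)-\log2,\qquad\Lambda=Jb .
\]

\begin{prop}\label{reduction}
With every sequence of centres one can associate a system of corrections so that
\[
p(\beta_\infty)=\max_\bw F_\bw(\beta_\infty).
\]
The corrections of the words of length at most $k+1$ depend only on $\beta_0,\dots,\beta_k$.
\end{prop}

We work on a torus $T=(\ZZ/L\ZZ)^2$, where $L$ is a power of $N$ much larger than the scales under consideration. For non-empty $Y\subset T$, let $t_k(Y)$ be the least number of balls of radius $\ell_k$ which cover $Y$ and have a connected intersection graph. This function is subadditive on sets that meet. Walking around a spanning tree and keeping every twentieth centre shows that
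\begin{equation}\label{scale}
t_{k+1}(Y)\le1+t_k(Y)/10 .
\end{equation}
For a family $U=(U_Y)$ of functions we set
\[
\|U\|_{k,\nu}=\max_v\sum_{Y\cap B(v,\ell_k)\neq\emptyset}e^{\nu t_k(Y)}\sup|U_Y| .
\]
We shall use the cluster expansion in the following form.

\begin{lemma}\label{cluster}
Consider finitely many objects $\omega$, with non-empty supports in $T$ and bounds $\zeta(\omega)\ge0$. Let $\nu\ge2$ and assume that, for all $v$,
\[
\sum_{\supp\omega\,\cap B(v,\ell_k)\ne\emptyset}\zeta(\omega)\,e^{\nu t_k(\supp\omega)}\le A\le1 .
\]
Let each set $\Ss$ of objects have a complex weight $z(\Ss)$, with $z(\emptyset)=1$ and $|z(\Ss)|\le\prod_{\omega\in\Ss}\zeta(\omega)$. Assume that $z$ is multiplicative on sets with disjoint supports. Then
\[
\sum_\Ss z(\Ss)=\exp\sum_Y\Psi_Y,
\]
where $\Psi_Y$ is a power series in the weights of the sets supported in $Y$. It is dominated term by term by a series depending only on the bounds $\zeta$, whose sum $\bar\Psi_Y$ satisfies $\|\bar\Psi\|_{k,\nu-2}\le A$.
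\end{lemma}

\begin{proof}
Write $t(\omega)=t_k(\supp\omega)$, and call two objects adjacent if their supports meet. The sum of $\zeta e^{\nu t}$ over the objects adjacent to $\omega$ is at most $t(\omega)$. Consider trees of adjacent objects with root $\omega$ and distinct siblings, and weight each by the product of $\zeta e^{(\nu-1)t}$ over its non-root vertices. By induction on the height, their total weight is at most $e^{t(\omega)}$.

A polymer $\Gamma$ is a non-empty connected set of objects. Put $t(\Gamma)=\sum t(\omega)$ and $\bar\zeta(\Gamma)=e^{(\nu-2)t(\Gamma)}\prod\zeta(\omega)$. Using spanning trees, we see that the sum of $\bar\zeta(\Gamma)e^{t(\Gamma)}$ over the polymers meeting a ball of radius $\ell_k$ is at most $A$. Hence the same sum over the polymers meeting a given polymer $\Gamma_1$ is at most $t(\Gamma_1)$.

This is the condition of Koteck\'y and Preiss \cite{KP}. By \cite[Proposition 5.3 and Theorem 5.4]{FV} it implies, with $\varphi_n$ the Ursell coefficients, that
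\[
\sum_{n\ge1}n\sum_{\Gamma_2,\dots,\Gamma_n}|\varphi_n(\Gamma_1,\dots,\Gamma_n)|\prod_{i\ge2}\bar\zeta(\Gamma_i)\le e^{t(\Gamma_1)},
\]
and that $\sum_\Ss z(\Ss)$ is the exponential of $\sum_n\sum\varphi_n(\Gamma_1,\dots,\Gamma_n)\prod z(\Gamma_i)$. Let $\Psi_Y$ collect the terms with total support $Y$. For non-zero terms $t_k(Y)\le\sum t(\Gamma_i)$. Summing over the polymers $\Gamma_1$ that meet a given ball gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
We shall remove the defects scale by scale. The argument consists of four claims. For the first two, suppose that some non-empty words have been declared \emph{dead}, and call the others \emph{alive}.

For $\sigma\in\tau^T$ we define sets of \emph{defects} $D_0\subset D_1\subset\cdots$. The set $D_0$ consists of the sites that mismatch a neighbour, each with mass $1$. Every macro-tile of level $0$ is \emph{safe}. For $j\ge1$, a macro-tile of level $j$ in $\sigma$ is safe if its distance from $D_{j-1}$ exceeds $4\ell_j$. We form $D_j$ by adding to $D_{j-1}$, with mass $2^j$, the lower left corner of each safe macro-tile of level $j$ whose word is dead. Whether $v\in D_j$, and with what mass, depends only on $\sigma$ in $B(v,6\ell_j)$.

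A \emph{$k$-island} is a non-empty set $K\subset D_k$ of diameter at most $\ell_k/4$, at distance more than $30\ell_k$ from $D_k\setminus K$. Its \emph{seat} is its lexicographically first point, in a local chart. It is \emph{clean} if it contains no $j$-island with $j<k$. Let $\Omega_k$ be the set of configurations with no $j$-island for any $j<k$.

\medskip
\noindent{\bf Claim 1:} {\it A $k$-island $K$ of $\sigma$, with seat $v$, can be repaired by a translation-invariant rule which reads $B(v,11\ell_k)$ and changes only $B(v,6\ell_k)$. The new configuration $\sigma^\circ$ satisfies $D_j(\sigma^\circ)=D_j(\sigma)\setminus K$ for all $j\le k$. Its macro-tiles of level $k$ around $v$ have a word $w$ all of whose prefixes are alive.}

\smallskip
\noindent{\it Proof of Claim 1:} Write $\ell=\ell_k$. By Lemma \ref{recog}, the sites at distance between $5\ell$ and $26\ell$ from $v$ lie in macro-tiles of level $k$, on one grid and with one word $w$. Those at distance about $10\ell$ are safe, as are their sub-tiles, and they contain no defect. So all prefixes of $w$ are alive.

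The grid squares at grid distance $6$ from the square of $v$ carry a valid ring of types. Fill it by (T2) and apply $S_w$. The result $\sigma^\circ$ is valid on $B(v,30\ell)$. Outside $B(v,12\ell)$ the sets $D_j$ are unchanged, by locality. Inside, every macro-tile of level $j\le k$ has the word $w|j$, so no defect is left. This proves Claim 1.

\medskip
Repairs of distinct $k$-islands do not interfere. Let $R_k$ perform all of them. If $j\le k$, a $j$-island of $R_k\sigma$ is far from the removed islands, so it is a $j$-island of $\sigma$. Hence $R_k$ maps $\Omega_k$ to $\Omega_{k+1}$.

By Lemma \ref{recog}, two safe macro-tiles are nested or disjoint. So the maximal safe macro-tiles of level at most $k$ partition $T$. We call them \emph{pieces}. The next two claims treat two cases together.
\begin{itemize}
\item \emph{Global case:} $\sigma\in\Omega_k$, $K=D_k$ and $Q=T$.
\item \emph{Local case:} $K$ is a clean $k$-island of $\sigma$ with seat $v$, and $Q$ is the union of the grid squares at grid distance at most $7$ from the square of $v$. The outer squares are safe, so $Q$ is a union of pieces.
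\end{itemize}
In both cases $n$ denotes the total mass of $K$.

\medskip
\noindent{\bf Claim 2:} {\it For $j<k$, the set $Q$ contains at most $Cn2^{-j}$ pieces of level $j$. In the local case $n\ge2^k$, and for given $v$ and $n$ at most $e^{Cn}$ patterns can occur on $B(v,6\ell_k)$. In the global case at most $\exp\big(Cn+C(k+1)|T|\ell_k^{-2}\big)$ configurations have total mass $n$.}

\smallskip
\noindent{\it Proof of Claim 2:} We first show that, for $j\le k$, each $u\in K\cap D_j$ has mass at least $2^j$ of $K\cap D_j$ within distance $\ell_j/16$. This is clear for $j=0$, and for $u\in D_j\setminus D_{j-1}$. Assume it for some $j<k$, and let $u\in K\cap D_j$. The set $D_j\cap B(u,\ell_j/8)$ is not a $j$-island. So there is $u'\in K\cap D_j$ with $\ell_j/8<|u-u'|\le31\ell_j$. The balls of radius $\ell_j/16$ about $u$ and $u'$ are disjoint and lie in $B(u,\ell_{j+1}/16)$. This completes the induction, and gives $n\ge2^k$ in the local case.

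A maximal $\ell_j$-separated subset of $K\cap D_j$ therefore has at most $n2^{-j}$ points. A site of $Q$ lying in a piece of level $j<k$ is within $5\ell_{j+1}$ of $K\cap D_j$, since otherwise it would lie in a safe macro-tile of level $j+1$. Comparing areas gives the number of pieces.

To describe a pattern, scan its sites in a fixed order. At each site not yet covered, record the piece containing it and the position of the site in that piece. There are at most $3^j|\tau|\ell_j^2$ records of level $j$. Give each of them the cost $C(j+1)$, with $C$ so large that the sum of $e^{-\text{cost}}$ over all records is at most $1/2$. Then at most $e^X$ non-empty lists of records have total cost at most $X$. The pieces of level less than $k$ cost at most $Cn$ in total. There are at most $|Q|\ell_k^{-2}$ pieces of level $k$, and in the local case $|Q|\ell_k^{-2}=225$ and $k+1\le n$. This proves Claim 2.

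\medskip
We now set up the renormalization. For $\sigma\in\tau^T$, let $W_0(\sigma)$ be $2^{-|T|}$ times the sum, over the spins $s$, of the Boltzmann weight of $\beta(H+\Phi)$. For $\sigma\in\Omega_{k+1}$, let $W_{k+1}(\sigma)$ be the sum of $W_k$ over the preimages of $\sigma$ in $\Omega_k$ under $R_k$. The sum of $W_k$ over $\Omega_k$ does not depend on $k$. Let $E(\sigma)$ be the number of mismatched edges. We prove the following statement by induction.

\smallskip
\noindent$(\mathrm H_k)$ {\it For $\beta\in O_k$ and $\sigma\in\Omega_k$ we have $W_k=\exp\big(h_k+\sum_YU^k_Y\big)$, where
\begin{gather*}
h_k(\sigma)=-\beta JE(\sigma)+\sum_vg_k(v,\sigma),\\
g_k(v,\sigma)=x(\beta)\,q_1(\sigma_v)+\beta\,q_2(\sigma_v)+\sum_{j<k}f_j(v,\sigma).
\end{gather*}
The functions $U^k_Y$ and $f_j(v,\cdot)$ are defined on $\tau^T$ and depend only on $\sigma$ in $Y$ and in $B(v,6\ell_j)$ respectively. Both families are translation-invariant. They are holomorphic in $\beta$, on $O_k$ and on $O_j$ respectively, and real for real $\beta$. On these discs,
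\[
\|U^k\|_{k,2^k\kappa}\le\delta,\qquad|f_j|\le\ell_{j+1}^{-10}\eta_j .
\]}

To obtain $(\mathrm H_0)$, sum over the spins $s$. Without $\Phi$ this gives $e^{h_0}$. The remaining factor is the mean of $\prod_Ye^{-\beta\Phi_Y}$ for a complex product measure, each factor of which has total mass $1$ and total variation at most $2$. Expand the product in the quantities $e^{-\beta\Phi_Y}-1$. Then apply Lemma \ref{cluster} to the sets $Y$, with $\nu=\kappa+2$ and $\zeta(Y)=2^{|Y|}\,4b\sup|\Phi_Y|$. We may take $A=36b\|\Phi\|_\lambda\le\delta$.

Assume $(\mathrm H_k)$. Let $j<k$, and let $M=S_{wd}(t)$ be a macro-tile of level $j+1$ whose $4\ell_{j+1}$-neighbourhood is valid. The sum of $f_j$ over one of its sub-tiles of level $j$ is a function of $w$ and of the types within grid distance $6$. By (T3), the sum of $f_j$ over $M$ therefore depends only on $wd$ and $q(t)$. We write it as
\[
e^0_{wd}+e^1_{wd}\,q_1(t)+e^2_{wd}\,q_2(t).
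\]
These coefficients are bounded by $2\ell_{j+1}^{-8}\eta_j$ on $O_j$. By Cauchy's estimates they are corrections in the sense of Section \ref{digits}. So \eqref{rec} defines $F_w$, $x_w$ and $y_w$ for $|w|\le k$. By (T4) and induction on the level, a safe macro-tile $M=S_u(t)$ of level $j\le k$ satisfies
\begin{equation}\label{value}
\sum_{v\in M}g_j(v,\sigma)=\ell_j^2F_u+x_u\,q_1(t)+y_u\,q_2(t).
\end{equation}
We declare a word $u$ of length $j$ to be \emph{dead} if $\Delta_u(\beta_j)\ge\Lambda2^j$. This specifies $D_k$ and $R_k$.

\medskip
\noindent{\bf Claim 3:} {\it Let $\beta\in O_k$. If $J$ is large enough, then in the global and local cases respectively}
\begin{align*}
\re h_k(\sigma)&\le|T|\,p_k(\beta_k)+Cb\,|T|\ell_k^{-2}-\Lambda n/5,\\
\re\big(h_k(\sigma)-h_k(\sigma^\circ)\big)&\le-\Lambda n/5 .
\end{align*}

\noindent{\it Proof of Claim 3:} In this proof $F$, $p_k$ and $\Delta$ are evaluated at $\beta_k$. Let $M$ be a piece with level $j$ and word $u$, and write $G(M)=\sum_{v\in M}g_k(v,\sigma)$. The terms $f_i$ with $i\ge j$ contribute at most $1$ to $G(M)$. Both $\beta$ and $\beta_k$ lie in $O_j$. So \eqref{value}, \eqref{der} and Lemma \ref{tame} give
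\begin{equation}\label{any}
\re G(M)\le|M|\,p_k-\Delta_u/2+Cb .
\end{equation}
If $u$ is alive and is a prefix of a word $w$ of length $k$, they also give
\begin{equation}\label{native}
\big|G(M)-|M|F_w\big|\le C\sqrt{b\Lambda}\;2^{j/2}.
\end{equation}

Each point of $D_0$ contributes at least $1/2$ to $E$, and $J\re\beta\ge0.99\Lambda$. Each point of $D_j\setminus D_{j-1}$, with $1\le j\le k$, is the corner of a piece with a dead word, for which $\Delta_u\ge\Lambda2^j-C$. So the mismatches and the terms $\Delta_u/2$ together cost at least $0.49\Lambda n$. The global inequality now follows from \eqref{any} and Claim 2.

In the local case, $g_k(\cdot,\sigma)$ and $g_k(\cdot,\sigma^\circ)$ agree outside $Q$. Let $w$ be the word of Claim 1. Call a piece of $\sigma$ in $Q$ \emph{foreign} if its word is not a prefix of $w$. Pieces with dead words are foreign, and foreign pieces have level at least $1$.

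Every foreign piece lies in the smallest rectangle containing $K$. Indeed, suppose that a piece of level $j\ge1$ has a site outside this rectangle. Move that site straight away from the rectangle until it reaches an outer square of $Q$. Its distance from $D_0$ stays larger than $4\ell_j$. By Lemma \ref{recog} the word of level $j$ is constant along the way, so it is $w|j$. Hence the foreign pieces have total area at most $\ell_k^2/4$.

Apply \eqref{any} to the foreign pieces, with $p_k=F_w+\Delta_w\ell_k^{-2}$ and $\Delta_w<\Lambda2^k\le\Lambda n$. Apply \eqref{native} to the other pieces, and to the $225$ squares of $\sigma^\circ$ in $Q$. The terms in $F_w$ cancel. With Claim 2 we get
\[
\re\big(h_k(\sigma)-h_k(\sigma^\circ)\big)\le-0.49\Lambda n+\Lambda n/4+C\sqrt{b\Lambda}\;n .
\]
Since $\sqrt{b\Lambda}=\Lambda/\sqrt J$, this proves Claim 3.

\medskip
\noindent{\bf Claim 4:} {\it If $J$ is large enough, then $(\mathrm H_k)$ implies $(\mathrm H_{k+1})$.}

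\smallskip
\noindent{\it Proof of Claim 4:} Write $\ell=\ell_k$ and $\nu=2^k\kappa$. An \emph{excitation} $\omega$ is a site $v$ together with a pattern on $B(v,6\ell)$. Its support is $B(v,40\ell)$. Let $\sigma^\omega$ be obtained by writing this pattern into $\sigma$. We say that $\omega$ is \emph{admissible} for $\sigma$ if $\sigma^\omega$ has a clean $k$-island with seat $v$ whose repair gives back $\sigma$. Admissibility and the difference $h_k(\sigma^\omega)-h_k(\sigma)$ depend only on $\sigma$ in the support. A set $\Ff$ of excitations is admissible if its members are, and their islands are more than $30\ell$ apart. We then write all the patterns into $\sigma$ and call the result $\sigma^\Ff$.

For admissible $\Ff$, a ball of radius $6\ell$ meets at most one of the rewritten squares. So the defects of $\sigma^\Ff$ are those of $\sigma$ together with the inserted islands, and $h_k$ changes additively. If $\sigma\in\Omega_{k+1}$, it follows that $\sigma^\Ff\in\Omega_k$, that its $k$-islands are exactly the inserted ones, and that $R_k\sigma^\Ff=\sigma$. Conversely, each preimage of $\sigma$ arises in this way from its own islands, and from no other set $\Ff$. Therefore
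\[
\frac{W_{k+1}(\sigma)}{W_k(\sigma)}=\sum_{\Ff\text{ admissible}}\ \prod_{\omega\in\Ff}e^{h_k(\sigma^\omega)-h_k(\sigma)}\prod_Ye^{U^k_Y(\sigma^\Ff)-U^k_Y(\sigma)} .
\]
Expand the last product in the quantities $e^{U^k_Y(\sigma^\Ff)-U^k_Y(\sigma)}-1$. We obtain a sum of the form treated in Lemma \ref{cluster}, which makes sense for every $\sigma\in\tau^T$. The objects are the sets $Y$, and the excitations which are admissible for some configuration. The weight is $0$ when the chosen excitations do not form an admissible set. Weights are multiplicative on disjoint supports, and depend on $\sigma$ only through the supports.

We take $\zeta(Y)=3\sup|U^k_Y|$. By Claim 3 we may take $\zeta(\omega)=e^{-\Lambda n(\omega)/5}$, where $n(\omega)$ is the least possible mass of the island of $\omega$. By Claim 2, the excitations contribute to the sum in Lemma \ref{cluster} at most
\[
(83\ell)^2e^{1600\nu}\sum_{n\ge2^k}e^{(C-\Lambda/5)n}\le\sum_{n\ge1}e^{(C'-Jb/5)n},
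\]
where $C'$ depends only on $\tau$. For large $J$ this is at most $\delta=10^{-4}b^{-2}$, for all $k$ and all $b\ge1$. So the lemma applies with $A=4\delta$. We obtain $W_{k+1}=\exp(h_k+\sum_YV_Y)$ on $\Omega_{k+1}$, where $V=U^k+\Psi$ and $\|V\|_{k,\nu-2}\le5\delta$.

Split $V$ in two by setting
\[
f_k(v,\sigma)=\sum_{Y\ni v,\ t_k(Y)\le3}\frac{V_Y(\sigma)}{|Y|},\qquad U^{k+1}_Y=\begin{cases}V_Y&\text{if }t_k(Y)\ge4,\\0&\text{otherwise.}\end{cases}
\]
Then $f_k$ has range $6\ell$, and $|f_k|\le5\delta e^{2-\nu}\le\ell_{k+1}^{-10}\eta_k$ by the choice of $\kappa$. If $t_k(Y)\ge4$, then \eqref{scale} gives
\[
2\nu\,t_{k+1}(Y)-(\nu-2)\,t_k(Y)\le-\nu .
\]
A ball of radius $\ell_{k+1}$ is covered by $N^2$ balls of radius $\ell_k$. Hence $\|U^{k+1}\|_{k+1,2\nu}\le5N^2e^{-\nu}\delta\le\delta$. The new terms are holomorphic on $O_k$, because the series converge uniformly. This proves Claim 4.

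\medskip
At every stage, a term indexed by $Y$ is computed from objects supported in $Y$. So the functions $f_k$, the corrections and the dead words do not depend on $L$, once $L$ is large. The step from $k$ to $k+1$ uses only the centres $\beta_0,\dots,\beta_k$.

It remains to compute the pressure. Take $\beta=\beta_\infty$, so that all weights are positive. We have $|\sum_YU^k_Y|\le|T|\ell_k^{-2}$. By the global cases of Claims 2 and 3,
\[
p(\beta_\infty)\le p_k(\beta_k)+Cb(k+1)\ell_k^{-2}.
\]

For a lower bound, let $w$ be a maximizer of length $k$ at $\beta_k$. By Lemma \ref{tame} its prefixes $u$ satisfy $\Delta_u\le Cb<\Lambda$ at their own centres, so they are alive. Wrap around $T$ a macro-tile of side $L$ whose word begins with $w$, and apply $R_0,\dots,R_{k-1}$. There are no defects away from the seam, so only a neighbourhood of the seam is changed, of width independent of $L$. By \eqref{value}, the resulting element of $\Omega_k$ satisfies
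\[
\log W_k\ge|T|\big(p_k(\beta_k)-Cb\,\ell_k^{-2}\big)-O(L).
\]
Let $L\to\infty$ and then $k\to\infty$. We get $p(\beta_\infty)=\lim p_k(\beta_k)=\max_\bw F_\bw(\beta_\infty)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

By Proposition \ref{reduction} we know the pressure at one point at a time, with corrections that depend on the point. We must deduce that $p$ has points of non-differentiability arbitrarily close to $b$. This will prove the theorem, since $b$ may be chosen anywhere in $(1,B)$.

Given a sequence of centres, let $F^m_\bw$ be defined by \eqref{rec} after the corrections of all words longer than $m+1$ have been replaced by $0$. It is holomorphic on $O_m$ and depends only on $\beta_0,\dots,\beta_m$. The recursion is linear, so $F^{m+1}_\bw-F^m_\bw$ and its derivative are bounded by $C\eta_{m+1}$ on $O'_{m+1}$.

Let $\beta$ be real with $|\beta-\beta_m|\le r_m/4$. We may replace all centres after $\beta_m$ by $\beta$ without changing $F^m_\bw$. Proposition \ref{reduction} then gives
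\begin{equation}\label{approx}
\big|p(\beta)-\max_\bw F^m_\bw(\beta)\big|\le C\eta_m .
\end{equation}

Let $i$ be large and take $\beta_0=\dots=\beta_i=b$. Let $\beta^*$ be the point given by Lemma \ref{cross} for the functions $F^i_\bw$. Put
\[
n=i^2,\qquad\rho=(2/N^2)^n,\qquad I=[\beta^*-\rho,\ \beta^*+\rho].
\]
Then $I$ lies within $r_i/4$ of $b$. Suppose that $p$ is differentiable at every point of $I$. Since $p$ is convex, $p'$ is continuous there and $p'(I)$ is an interval. We estimate its length in two ways.

\medskip
\noindent$\bullet$ {\bf The interval $p'(I)$ is long.}

\noindent Use \eqref{approx} with $m=i$, the two maximizers of Lemma \ref{cross}, and the bound on second derivatives in \eqref{der}. They give
\[
p(\beta^*+\rho)+p(\beta^*-\rho)-2p(\beta^*)\ge\gamma_i\rho-C\rho^2-C\eta_i .
\]
So the length of $p'(I)$ is at least $\gamma_i-C\rho-C\eta_i/\rho$. For large $i$ this exceeds $\gamma_i/2$.

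\medskip
\noindent$\bullet$ {\bf The interval $p'(I)$ is short.}

\noindent Fix $\beta\in I$ and take $\beta_k=\beta$ for all $k>i$. By Proposition \ref{reduction} there is an infinite word with $p(\beta)=F_\bw(\beta)$. For $m>i$ we have $p(\beta)\le F^m_\bw(\beta)+C\eta_m$, while \eqref{approx} gives
\[
p(\beta\pm r_m/4)\ge F^m_\bw(\beta\pm r_m/4)-C\eta_m .
\]
Form the left and right difference quotients and let $m\to\infty$. Since $\eta_m/r_m\to0$, we obtain $p'(\beta)=\lim_m(F^m_\bw)'(\beta)$.

Hence $p'(\beta)$ is within $C\eta_i$ of $(F^i_\bw)'(\beta)$. By \eqref{der}, this is within $C\rho$ of $(F^i_\bw)'(\beta^*)$. By \eqref{rec} and \eqref{der}, the last number is determined up to $C\rho$ by the first $n$ digits of $\bw$. The functions $F^i$ do not depend on the choice of $\beta\in I$. So $p'(I)$ is covered by $3^n$ intervals of length $C(\rho+\eta_i)$, and its length is at most
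\[
C\,(6/N^2)^{i^2}+C\,3^{i^2}e^{-2^i}.
\]
For large $i$ this is smaller than $\gamma_i/2$, because $\gamma_i$ decays only exponentially.

\medskip
The two estimates are incompatible. So for every large $i$ the function $p$ has a point of non-differentiability within $r_i$ of $b$. Theorem \ref{main} is proved. \qed

\section{Discussion and examples}

Let us return to the convex set of \cite{CGG}. Every tiling by $\tau$ has an infinite word $\bw$, and every infinite word occurs. When all corrections are zero, \eqref{value} shows that $F_\bw$ is the scalar product of $(x(\beta),\beta)$ with the mean charge of such a tiling. So $\max_\bw F_\bw$ is the support function of a planar projection of the zero set of the asymptotic Thurston semi-norm. By Lemma \ref{cross}, this projection has a straight edge with normal $(\xi,1)$ for a dense set of $\xi\in[0,\log(3/2)]$. Theorem \ref{main} says that neither thermal fluctuations nor perturbations can smooth out this picture.

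We add a few comments on the statement.
\begin{itemize}
\item Several of its features are optimal. A convex function of $\beta$ has only countably many corners. The weak phase rule prevents coexistence on an open subset of $\mathcal B_\lambda$. The pressure of a finite-range interaction is analytic at high temperature, and at all temperatures in dimension one.
\item The complex zeros in $\beta$ of the torus partition functions of $H$ accumulate at every point of $[1,\infty)$. Indeed, a disc around such a point which is free of zeros for infinitely many tori would make the pressure analytic there, by Vitali's theorem.
\item Stacking independent copies of the model gives a nearest-neighbour interaction with the same pressure in every dimension $d\ge3$. We have proved persistence under perturbations only in the plane.
\end{itemize}

The set of spin values is enormous, and the construction says nothing about familiar models. Two questions remain.
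\begin{itemize}
\item {\bf Question 1}: Can first-order transitions be dense in an interval of temperatures for a finite-range pair interaction with two spin values?
\item {\bf Question 2}: Does Lebesgue-almost every nearest-neighbour interaction have a single phase? Convexity only shows that, almost surely, all its phases have the same nearest-neighbour marginals.
\end{itemize}

\end{document}
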